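# Sharp Sobolev regularity for planar absolute minimizers and ∞-harmonic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a planar absolute minimizer for a strongly convex $C^{1,1}$ Hamiltonian $H$. We prove that $u\in W^{2,p}_{\rm loc}$ for some $p>1$, and that for every $\alpha>0$ we have $H(Du)^\alpha\in W^{1,q}_{\rm loc}$ for some $q>2$. For $H\in C^2$ we obtain the optimal ranges of $p$ and $q$. In particular, every planar ∞-harmonic function belongs to $W^{2,p}_{\rm loc}$ for all $p<3/2$, and $|Du|\in W^{1,q}_{\rm loc}$ for all $q<3$.

## 1. Introduction

A locally Lipschitz function $u$ on a domain $\Omega\subset\mathbb R^2$ is an *absolute minimizer* for $H$, written $u\in AM_H(\Omega)$, if on every open $V\Subset\Omega$ it minimizes $\operatorname{ess\,sup}_V H(Du)$ for its own boundary values. For $H(\xi)=|\xi|^2/2$ these are the ∞-harmonic functions.

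Fix $0<\lambda\le\Lambda$. Let $\mathcal H$ be the class of $H\in C^{1,1}(\mathbb R^2)$ with
$$H(0)=\min H=0,\qquad \lambda I\le D^2H\le\Lambda I\quad\text{a.e.}$$

### Previous results

Koch, Zhang and Zhou [KZZ] proved that planar ∞-harmonic functions satisfy $|Du|^\alpha\in W^{1,2}_{\rm loc}$ for all $\alpha>0$. For general $H$, Miao, Peng and Zhou [MPZ] proved
$$H(Du)^\alpha\in W^{1,2}_{\rm loc}\qquad\text{for }\alpha>\tfrac12-\tau_H(0).$$
Here $0<\tau_H(0)\le\frac12$, with $\tau_H(0)=\frac12$ if $H\in C^2$.

Planar absolute minimizers are $C^1$ [S, WY, PWZ]. For ∞-harmonic functions, Evans and Savin [ES] proved $C^{1,\alpha}$ regularity. Xu [X] recently proved $C^{1,1/3}$ regularity; see also [B, STU].

The conjectured optimal regularity of ∞-harmonic functions, stated for example in [MPZ], is $C^{1,1/3}\cap W^{2,p}_{\rm loc}$ for $p<3/2$. The integral regularity conjectures are listed as open in [X, §1.1]. To my knowledge, neither $u\in W^{2,1}_{\rm loc}$ nor any exponent $q>2$ for $D|Du|$ was known, even for ∞-harmonic functions.

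### New results

**Theorem 1.** Let $H\in\mathcal H$, $u\in AM_H(\Omega)$ and $h=H(Du)$. Let $B_{3R}\Subset\Omega$ and $M=\sup_{B_{3R}}\sqrt h$.

**(a)** For every $\alpha>0$, $h^\alpha\in W^{1,2}_{\rm loc}(\Omega)$ and
$$\int_{B_R}|Dh^\alpha|^2\le C(\lambda,\Lambda)\frac{1+\alpha^2}{R^2}\int_{B_{2R}}h^{2\alpha}.$$

**(b)** There is $\gamma=\gamma(\lambda,\Lambda)>0$ with the following property. If
$$2\le q<3,\qquad q-2<2\alpha\gamma q,\tag{1}$$
then $h^\alpha\in W^{1,q}_{\rm loc}(\Omega)$ and
$$\int_{B_R}|Dh^\alpha|^q\le CM^{2\alpha q}R^{2-q}.$$
If $H$ has a second-order Taylor expansion at $0$, one may take $\gamma=1/3$.

**(c)** If
$$1<p<p_*:=1+\frac{2\sqrt{\lambda\Lambda}}{(\sqrt\lambda+\sqrt\Lambda)^2},$$
then $u\in W^{2,p}_{\rm loc}(\Omega)$ and
$$\int_{B_R}|D^2u|^p\le CM^pR^{2-p}.$$
If $H\in C^2$, this holds for all $1<p<3/2$. If $H\in C^{2,1}_{\rm loc}$, then also $D^2u\in L^{3/2,\infty}_{\rm loc}(\Omega)$.

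The constants in (b) and (c) depend only on $\lambda,\Lambda$ and the exponents. In the assertions that assume extra smoothness, they may also depend on $H$ and on an upper bound for $M$.

**Corollary 2.** Let $u$ be ∞-harmonic in a planar domain. Then $u\in W^{2,p}_{\rm loc}$ for all $p<3/2$, and $D^2u\in L^{3/2,\infty}_{\rm loc}$. For $\beta>0$, $|Du|^\beta\in W^{1,q}_{\rm loc}$ whenever $q<3$ and $q(3-\beta)<6$.

**Sharpness.** Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ shows that each of these restrictions is necessary. Near the $x_2$-axis and away from $0$, it has $|D^2u|\simeq|x_1|^{-2/3}$ and $\big|D|Du|^\beta\big|\simeq|x_1|^{-1/3}$. Moreover, $D|Du|^\beta$ is homogeneous of degree $\beta/3-1$. For general $H\in\mathcal H$, I do not claim that $p_*$ and $\gamma$ are optimal.

**Local hypotheses.** In [MPZ] the bounds on $D^2H$ are assumed only locally. This case reduces to ours. Given $U\Subset\Omega$, replace $H$ by $\chi H+A(|\xi|-\varrho)_+^2$, where $\chi\in C_c^\infty$ equals $1$ on $B_{2\varrho}$, and $\varrho$ and then $A$ are large. The new Hamiltonian lies in some class $\mathcal H$, and it has the same sublevel sets at all levels relevant to $u|_U$.

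### Method

Part (a) uses the sign of the Hessian determinant, as in [KZZ, MPZ]. Parts (b) and (c) rest on two further estimates for an elliptic regularization.

The first is the pointwise inequality $|\det D^2v|\le C|D^2v|$. We prove it by a Rouché-type argument with solutions of the hodograph equation. The parabolic nature of that equation goes back to Aronsson and is central in [B, X]. The principle that injectivity forces nondegeneracy appears in [B]. Our degree argument is in the spirit of the Finn–Osserman curvature estimate for minimal graphs.

The second is a Jacobian identity for third derivatives, which produces the exponent $3/2$.

## 2. Preliminaries

Unless stated otherwise, $c,C>0$ depend only on $\lambda,\Lambda$ and the exponents. The class $\mathcal H$ is compact under local uniform convergence. It is invariant under
$$H^s(\xi)=s^{-2}H(s\xi),\qquad \tilde u(x)=\frac{u(x_0+rx)}{rs}.\tag{2}$$
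This scaling maps $AM_H$ to $AM_{H^s}$ and divides $h$ by $s^2$.

We use the following known facts, with $H\in\mathcal H$.

**(F1)** [BJW, ACJS] Continuous boundary data on a disc have a unique absolutely minimizing extension. Absolute minimizers are characterized by comparison with the cones $C^H_a(x)=\max_{H(\xi)\le a}\xi\cdot x$. Two consequences are the following (see also [MPZ, §5.1 and Appendix B]).

- $L$-Lipschitz boundary data give a $CL$-Lipschitz extension.
- If $H_j\to H$ and $AM_{H_j}\ni u_j\to u$ locally uniformly, then $u\in AM_H$.

**(F2)** [Y] For smooth $H$, viscosity solutions of $D^2u(DH(Du),DH(Du))=0$ are absolute minimizers.

**(F3)** [PWZ] Planar absolute minimizers are $C^1$.

**(F4)** [AIM] A nonconstant planar quasiregular map is a holomorphic function composed with a quasiconformal homeomorphism, and the latter is locally bi-Hölder. Hence such a map is open and discrete, has positive local indices, and takes no value to infinite order.

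### The regularized equation

Let $H\in\mathcal H$ be smooth. For $\xi\ne0$ put
$$\rho=|DH|,\qquad \nu=DH/\rho=(\cos\theta,\sin\theta),\qquad \tau=(-\sin\theta,\cos\theta),$$
$$a_0=\frac{D^2H(\tau,\tau)}\rho,\qquad a_1=\frac{D^2H(\nu,\tau)}\rho,\qquad a_2=\frac{D^2H(\nu,\nu)}\rho.$$
Then $\rho\simeq|\xi|\simeq\sqrt H$, $|a_i|\le\Lambda/\rho$ and $a_0\ge\lambda/\rho$. Also
$$D_\xi\theta=a_1\nu+a_0\tau,\qquad D_\xi\log\rho=a_2\nu+a_1\tau.\tag{3}$$

Fix a smooth $\chi:[0,\infty)\to[0,1]$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. For $0<\varepsilon<1/2$, an *$\varepsilon$-solution* is a smooth solution of
$$\operatorname{tr}\big(A_\varepsilon(Dv)D^2v\big)=0,\qquad A_\varepsilon=\varepsilon I+(1-\varepsilon)\chi(H/\varepsilon)\,\nu\otimes\nu.$$
Put $J=-\det D^2v$. Ellipticity gives $|D^2v|^2\le C_\varepsilon J$. Thus $J\ge0$, and $Dv$ is open or constant by (F4).

For an $\varepsilon$-solution we write $h=H(Dv)$ and evaluate $\rho,\nu,\tau,\theta,a_i$ at $Dv$. We use the notation
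$$f_\nu=\nu\cdot Df,\qquad f_\tau=\tau\cdot Df,\qquad \{f_1,f_2\}=(f_1)_\nu(f_2)_\tau-(f_1)_\tau(f_2)_\nu.$$
The bracket is the Jacobian of $(f_1,f_2)$. Hence $\int f_1\{f_2,f_3\}$ is invariant under cyclic permutations when one factor has compact support. Although $\theta$ may be multivalued, only $D\theta$ will occur. Note that $\operatorname{div}\nu=\theta_\tau$ and $\operatorname{div}\tau=-\theta_\nu$.

Let
$$e=D^2v(\nu,\nu),\qquad g=D^2v(\nu,\tau),\qquad k=D^2v(\tau,\tau).$$
On $\{h\ge\varepsilon\}$ we have
$$\begin{gathered}e=-\varepsilon k,\qquad J=g^2+\varepsilon k^2,\qquad Dh=\rho(e\nu+g\tau),\\ \theta_\nu=a_0g+a_1e,\qquad \theta_\tau=a_0k+a_1g.\end{gathered}\tag{4}$$
In particular, on this set,
$$|Dh|^2\le ChJ,\qquad |\theta_\nu|^2\le CJ/h,\qquad \{h,\theta\}=-\rho a_0J.\tag{5}$$

Symmetry of third derivatives gives
$$g_\nu-e_\tau=(k-e)\theta_\nu-2g\theta_\tau,\qquad g_\tau-k_\nu=(k-e)\theta_\tau+2g\theta_\nu.\tag{6}$$
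These two identities hold for the Hessian of any smooth function in any smooth frame with angle $\theta$.

Set
$$K=\rho^2k,\qquad G=\rho^2g.$$
By (3), $(\log\rho)_\nu=a_1g+a_2e$ and $(\log\rho)_\tau=a_1k+a_2g$. By (4), $g\theta_\nu-e\theta_\tau=a_0J$. Therefore, on $\{h>\varepsilon\}$,
$$\begin{aligned}\rho^{-2}(G_\nu+\varepsilon K_\tau)&=g_\nu-e_\tau+2a_1J=-(k+e)\theta_\nu,\\ \rho^{-2}(G_\tau-K_\nu)&=g_\tau-k_\nu+2a_2J=(k+e)\theta_\tau+2(a_0+a_2)J.\end{aligned}$$
We obtain the system
$$\begin{aligned}G_\nu+\varepsilon K_\tau&=-(1-\varepsilon)K\theta_\nu,\\ G_\tau-K_\nu&=(1-\varepsilon)K\theta_\tau+2\rho^2(a_0+a_2)J.\end{aligned}\tag{7}$$
It contains no third derivatives of $H$.

## 3. Determinant estimates and approximation

For $v\in C^1$, define the distribution $\mu_v=-\det D^2v$ by
$$\langle\mu_v,\phi\rangle=\frac12\int\Big(|Dv-\xi|^2\Delta\phi-D^2\phi(Dv-\xi,Dv-\xi)\Big).$$
This does not depend on the constant vector $\xi$. If $\mu_v\ge0$, then
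$$\mu_v(B_r)\le C\sup_{B_{2r}}|Dv-\xi|^2.\tag{8}$$
In particular, $\mu_v$ then has no atoms.

Say that $v$ has *property $(O_\varepsilon)$* if $\mu_v\ge0$ and
$$(t-s)^2\le C_0\,\mu_v\big(\overline B_{2r}\cap\{s\le\sqrt h\le t\}\big)$$
whenever $\overline B_{2r}$ lies in the domain, $[s,t]\subset\sqrt h(\overline B_r)$ and $s>\sqrt\varepsilon$. This implies
$$\operatorname{osc}_{B_r}\sqrt h\le\sqrt\varepsilon+\big(C_0\,\mu_v(\overline B_{2r})\big)^{1/2}.\tag{9}$$

**Lemma 3.** Every $\varepsilon$-solution has property $(O_\varepsilon)$, with $C_0=C_0(\lambda,\Lambda)$. For $\beta>0$ and $\zeta\in C_c^\infty$,
$$\int_{\{h>\varepsilon\}}\zeta^2h^{\beta-1}J\le C(\lambda,\Lambda)(1+\beta^{-2})\int h^\beta\big(|D\zeta|^2+|\zeta||D^2\zeta|\big).\tag{10}$$

*Proof.* Let $d=t-s$ and $w=\min(\max(\sqrt h,s),t)$. By (5), $|Dw|^2\le CJ\mathbf 1_{\{s<\sqrt h<t\}}$. If $w$ oscillates by at least $d/3$ on every circle $\partial B_\varrho$ with $r<\varrho<2r$, then $\int_{B_{2r}}|Dw|^2\ge cd^2$, as required.

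Otherwise, on one such circle $\sqrt h$ omits an open interval $I\subset(s,t)$ of length $d/3$. The connected ring $\{\sqrt H\in I\}$ meets $Dv(B_\varrho)$ and misses $Dv(\partial B_\varrho)$. Since $Dv$ is open, the ring is contained in $Dv(B_\varrho)$. Its area is at least $cd^2$, because $\sqrt H$ is Lipschitz. The area formula now gives $(O_\varepsilon)$.

For (10), let $\phi=\zeta^2$ and $\psi=(h^\beta-\varepsilon^\beta)_+$. By (5), and then by integrating $\theta_\tau=\operatorname{div}\nu$ by parts,
$$\begin{aligned}\beta\int_{\{h>\varepsilon\}}\phi\, h^{\beta-1}\rho a_0J&=-\int\phi\{\psi,\theta\}=\int\psi(\phi_\nu\theta_\tau-\phi_\tau\theta_\nu)\\&=-\int\big(\psi_\nu\phi_\nu+\psi D^2\phi(\nu,\nu)+2\psi\phi_\tau\theta_\nu\big).\end{aligned}$$
By (5), the last expression is at most
$$C(1+\beta)\int_{\{h>\varepsilon\}}h^{\beta-1/2}J^{1/2}|\zeta||D\zeta|+\int h^\beta|D^2\phi|.$$
Since $\rho a_0\ge\lambda$, Young's inequality gives (10). ∎

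**Lemma 4.** Let $H_j\to H$ in $\mathcal H$. Let $u_j\in C^1$ have uniformly bounded gradients and converge locally uniformly to $u\in C^1$. Suppose that $u_j$ has property $(O_{\varepsilon_j})$ for $H_j$, where $0\le\varepsilon_j\to0$. Then:

- $Du_j\to Du$ in $L^2_{\rm loc}$, and $\mu_{u_j}\rightharpoonup\mu_u$;
- $h_j=H_j(Du_j)\to h=H(Du)$ locally uniformly;
- $u$ has property $(O_0)$.

*Proof.* By (8), we may assume that $\mu_{u_j}\rightharpoonup\bar\mu$. We claim that $\limsup h_j(x)\le h(x)$ whenever $x$ is not an atom of $\bar\mu$.

Suppose not. By (9), there are $a,r>0$ such that, along a subsequence, $h<a\le h_j$ on $\overline B_r(x)$. Follow an integral curve from $x$ of the continuous unit field $\nu_j=DH_j(Du_j)/|DH_j(Du_j)|$. Along this curve $u_j$ increases at the rate
$$Du_j\cdot\nu_j\ge C_a^{H_j}(\nu_j)\ge c\sqrt a.$$
So the curve reaches a point $y_j\in\partial B_r(x)$. Subadditivity of the cone gives $u_j(y_j)-u_j(x)\ge C_a^{H_j}(y_j-x)$. In the limit, $u(y)-u(x)\ge C_a^H(y-x)$ for some $y\in\partial B_r(x)$. This contradicts $h<a$ on the segment $[x,y]$, and the claim follows.

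Strong convexity gives
$$\tfrac\lambda2|Du_j-Du|^2\le H(Du_j)-h-DH(Du)\cdot(Du_j-Du).$$
Here $H(Du_j)-h_j\to0$ uniformly, and $Du_j\rightharpoonup Du$. The claim and Fatou's lemma therefore give strong $L^2_{\rm loc}$ convergence.

It follows that $\bar\mu=\mu_u$, which has no atoms. By (9), the $h_j$ are locally equicontinuous, so they converge locally uniformly to $h$. Finally, apply $(O_{\varepsilon_j})$ to $[s+\eta,t-\eta]$, and let $j\to\infty$ and then $\eta\to0$. This gives $(O_0)$. ∎

For $H\in\mathcal H$, let $H_j\in\mathcal H$ be its mollification at scale $1/j$, minus the tangent plane of the mollification at $0$.

**Lemma 5.** Let $u\in AM_H(\Omega)$, let $B\Subset\Omega$ be a disc, and let $\bar\varepsilon_j>0$ be arbitrary. There are $\varepsilon_j$-solutions $v_j$ for $H_j$ in $B$, with $\varepsilon_j<\bar\varepsilon_j$ and $\varepsilon_j\to0$, such that $v_j\to u$ and $H_j(Dv_j)\to h$ locally uniformly, and $\mu_{v_j}\rightharpoonup\mu_u$. Moreover, $u$ has property $(O_0)$.

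*Proof.* Choose smooth, uniformly Lipschitz $\varphi_j\to u$ on $\partial B$. Let $u_j\in AM_{H_j}(B)$ have boundary values $\varphi_j$. By (F1), the $u_j$ are uniformly Lipschitz and converge uniformly to $u$.

Fix $j$. Smooth data on a disc satisfy the three-point condition. By [GT, Lemma 12.6 and Theorem 12.7], there are $\varepsilon$-solutions with boundary values $\varphi_j$ and with gradients bounded independently of $\varepsilon$. Any uniform limit of these as $\varepsilon\to0$ is a viscosity solution of the equation in (F2). Indeed, $A_\varepsilon\to\nu\otimes\nu$ locally uniformly away from $0$, and that equation is trivial at zero gradient. By (F1) and (F2), the limit is $u_j$.

Using (F3), apply Lemma 4 first as $\varepsilon\to0$ and then as $j\to\infty$. A diagonal sequence has the required properties. ∎

**Proof of Theorem 1(a).** By (5), an $\varepsilon$-solution satisfies
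$$|D(h^\alpha-\varepsilon^\alpha)_+|^2\le C\alpha^2h^{2\alpha-1}J\,\mathbf 1_{\{h>\varepsilon\}}.$$
Apply (10) with $\beta=2\alpha$, and pass to the limit by Lemma 5. ∎

Passing to the limit in (10) also shows that, if $h\le1$ on $B_3\Subset\Omega$, then
$$\int_{B_2\cap\{h>0\}}h^{\beta-1}\,d\mu_u\le C_\beta\qquad\text{for all }\beta>0.\tag{11}$$

## 4. A pointwise Hessian inequality

**Lemma 6.** Let $v$ be an $\varepsilon$-solution near $\overline B_r(x_0)$. Let $\Psi$ be a smooth vector field near $Dv(\overline B_r(x_0))$ such that
$$D\Psi\text{ is symmetric},\qquad \operatorname{tr}(A_\varepsilon^{-1}D\Psi)=0.\tag{12}$$
Suppose that $|\Psi(Dv)|<r/2$ on $\overline B_r(x_0)$, and put $\Phi(x)=x-\Psi(Dv(x))$. Then in $B_r(x_0)$ the map $\Phi$ takes the value $\Phi(x_0)$ only at $x_0$, and $D\Phi(x_0)\ne0$.

*Proof.* With $T=A_\varepsilon(Dv)^{1/2}$,
$$T^{-1}D\Phi\,T=I-(T^{-1}D\Psi\,T^{-1})(T\,D^2v\,T).$$
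Both matrices in parentheses are symmetric and trace-free. Their product is therefore multiplication by a complex number, and so is $T^{-1}D\Phi\,T$. Hence $\Phi$ is quasiregular.

On $\partial B_r(x_0)$ we have $|\Phi(x)-\Phi(x_0)-(x-x_0)|<r$. So $\Phi$ has degree $1$ at $\Phi(x_0)$. By (F4), $x_0$ is the only preimage, and its index is $1$.

By (F4) again, $\Phi-\Phi(x_0)$ has a first nonzero homogeneous Taylor term $P$ at $x_0$, of some degree $n$. Let $T_0=T(x_0)$. The map $y\mapsto T_0^{-1}P(T_0y)$ has complex-linear derivative, so it equals $ay^n$ with $a\ne0$. The index at $x_0$ is therefore $n$, and so $n=1$. ∎

We next construct enough fields satisfying (12).

**Lemma 7.** There are $\delta\in(0,1/8]$ and $C$, depending only on $\lambda,\Lambda$, with the following property. Let $H\in\mathcal H$ be smooth, let $\mathcal R=\{|H-1|\le\delta\}$, and let $\varepsilon<\varepsilon_0(H)$. Suppose that $\xi_0\in\mathcal R$ and that the symmetric matrix $A$ satisfies $\operatorname{tr}(A_\varepsilon(\xi_0)^{-1}A)=0$. Then there is a smooth $\Psi$ satisfying (12) near $\mathcal R$, with
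$$D\Psi(\xi_0)=A,\qquad \sup_{\mathcal R}|\Psi|\le C|A|.$$

*Proof.* We work in the $\xi$-plane, with coordinates $\theta$ and $t=1+2\delta-H\in[0,\frac12]$. Then $\mathcal R=\{\delta\le t\le3\delta\}$. By (3),
$$\tau\cdot D=a_0\partial_\theta,\qquad \nu\cdot D=-\rho\,\partial_t+a_1\partial_\theta.$$
For $\Psi=DW$, condition (12) reads
$$\mathcal L_\varepsilon W:=D^2W(\tau,\tau)+\varepsilon D^2W(\nu,\nu)=0.$$

*Step 1: the case $\varepsilon=0$.* The operator
$$\mathcal L_0W=a_0\big[(a_0W_\theta)_\theta+a_1W_\theta-\rho W_t\big]$$
is forward parabolic. Put $m(\theta)=(\rho^2/a_0)|_{t=0}$, so that $m\simeq1$. Let $V$ be the space of trigonometric polynomials $b_0$ of degree at most $2$ with $\int_0^{2\pi}m\,b_0\,\nu\,d\theta=0$.

For $b_0\in V$, define on $\{t=0\}$
$$\Psi_0(\theta)=\int_0^\theta m\,b_0\,\nu,\qquad W(0,\theta)=\int_0^\theta\frac{\Psi_0\cdot\tau}{a_0}.$$
Solve $\mathcal L_0W=0$ with this initial value. The solution is a periodic function plus a constant multiple of $\theta$, so $DW$ is single-valued.

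At $t=0$ we have $DW=\Psi_0$. Indeed, the tangential components agree, and both fields satisfy $(\tau\cdot\Psi)_\theta=-\nu\cdot\Psi$.

Write $D^2W(\nu,\nu)=\rho^2n$ and $D^2W(\nu,\tau)=\rho^2b$. Then $b=b_0$ at $t=0$. Apply (6) to $W$, with $(e,g,k)=\rho^2(n,b,0)$, and use (3). This gives
$$n=-b_\theta,\qquad \rho\, b_t=a_0b_{\theta\theta}+2a_1b_\theta+2(a_0+a_2)b.$$
Write the second equation as $b_t=d_2b_{\theta\theta}+d_1b_\theta+d_0b$, where $d_2\ge c$ and $|d_i|\le C$. The maximum principle gives $|b-b_0|\le Ct\|b_0\|_{C^2}$.

The function $y=b_\theta$ solves the divergence-form equation
$$y_t=(d_2y_\theta+d_1y+d_0b)_\theta.$$
The De Giorgi–Nash estimates up to the initial time [LSU, Ch. III, §§7–10] bound a Hölder norm of $y$ by $C\|b_0\|_{C^2}$. They use only these bounds on the coefficients. Hence, for some $\vartheta=\vartheta(\lambda,\Lambda)>0$,
$$|b-b_0|+|b_\theta-b_0'|\le Ct^\vartheta\|b_0\|_{C^2},\qquad |DW|+|D^2W|\le C\|b_0\|_{C^2}.\tag{13}$$
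The constants do not depend on $\delta$.

Let $\xi_0$ have angle $\theta_0$. For $\beta=(\beta_1,\beta_2)\in\mathbb R^2$, take
$$b_0=\beta_1+\beta_2\sin(\theta-\theta_0)+\big(1-\cos(\theta-\theta_0)\big)\,z\cdot\nu.$$
Since $\int m\,(1-\cos(\theta-\theta_0))\,\nu\otimes\nu\,d\theta\ge cI$, exactly one $z\in\mathbb R^2$ gives $b_0\in V$. It is linear in $\beta$, and $|z|\le C|\beta|$. Also $(b_0,b_0')(\theta_0)=\beta$. By (13), we can fix $\delta$ so that the linear map $\beta\mapsto(b,-n)(\xi_0)$ is within $1/4$ of the identity, for every $\xi_0\in\mathcal R$.

*Step 2: small $\varepsilon$.* Put $W_0=W$. For $i=1,2,3$, solve $\mathcal L_0W_i=-D^2W_{i-1}(\nu,\nu)$ with zero initial data. Then solve
$$\mathcal L_\varepsilon Z=-\varepsilon^4D^2W_3(\nu,\nu)\quad\text{in }\{0<t<\tfrac12\},$$
with $Z=0$ on the boundary. The function $W^\varepsilon=\sum_{i=0}^3\varepsilon^iW_i+Z$ satisfies $\mathcal L_\varepsilon W^\varepsilon=0$ and depends linearly on $b_0$.

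Normalize $\|b_0\|_{C^2}=1$. Since $\mathcal L_\varepsilon|\xi|^2\ge2$, the maximum principle gives $|Z|\le C_H\varepsilon^4$. Near $\xi_1\in\mathcal R$, use the coordinates
$$\xi=\xi_1+\varepsilon^{3/2}y_1\nu(\xi_1)+\varepsilon y_2\tau(\xi_1).$$
On $\{|y|\le c_H\}$, the operator $\varepsilon^2\mathcal L_\varepsilon$ has $C_H$-Lipschitz coefficients, which equal the identity at $y=0$. Interior Schauder estimates give $|D_yZ|+|D_y^2Z|\le C_H\varepsilon^4$ at $y=0$. Thus
$$\|DW^\varepsilon-DW\|_{C^1(\mathcal R)}\le C_H\varepsilon.$$

For $\varepsilon<\varepsilon_0(H)$, the map
$$\beta\mapsto\rho^{-2}\big(D^2W^\varepsilon(\nu,\tau),\,-D^2W^\varepsilon(\nu,\nu)\big)(\xi_0)$$
is therefore within $1/2$ of the identity. Choose $\beta$, with $|\beta|\le C|A|$, so that these two entries of $D^2W^\varepsilon(\xi_0)$ equal those of $A$. The equation makes the third entries equal as well. Take $\Psi=DW^\varepsilon$. ∎

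From now on $\delta$ is fixed as in Lemma 7.

**Proposition 8.** Let $v$ be an $\varepsilon$-solution with $\varepsilon<\varepsilon_0(H)$ and $|h-1|\le\delta$ in $B_{7/8}$. Put $N=(1+K^2)^{1/2}$. Then in $B_{3/4}$,
$$J+G^2+\varepsilon K^2+|D^2v|\le CN.\tag{14}$$

*Proof.* Let $x_0\in B_{3/4}$ with $J(x_0)>0$. The matrix $A=D^2v(x_0)^{-1}$ is admissible in Lemma 7 at $\xi_0=Dv(x_0)$. The resulting field $\Psi$ gives $D\Phi(x_0)=0$. By Lemma 6 with $r=1/8$, we must have $C|A|\ge1/16$.

Since $|A|=|D^2v|/J$ at $x_0$, we conclude that
$$J\le C|D^2v|\le C(|K|+J^{1/2}).$$
Hence $J\le CN$, which is trivial where $J=0$. The other bounds follow from (4). ∎

## 5. Estimates away from critical points

**Proposition 9.** Let $H\in\mathcal H$ and $u\in AM_H(B_1)$, with $|h-1|\le\delta/2$. Then
$$\int_{B_{1/4}}|Dh|^q\le C\quad(2\le q<3),\qquad \int_{B_{1/4}}|D^2u|^p\le C\quad(1<p<p_*).$$
If $H\in C^2$, the second bound holds for all $1<p<3/2$. If $H\in C^{2,1}_{\rm loc}$, then
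$$\int_{B_{1/4}}(|D^2u|-L)_+\le CL^{-1/2}\qquad\text{for all }L>0.$$
In the last two cases, $C$ also depends on the modulus of continuity, respectively the Lipschitz constant, of $D^2H$ on a fixed ball.

*Proof.* By Lemma 5 and weak lower semicontinuity, it suffices to prove uniform bounds for smooth $H$ and for $v$ as in Proposition 8. Put $\kappa=a_0/\rho^2\simeq1$. By (4) and (14),
$$\theta_\tau=\kappa K+O(N^{1/2}).$$

*Step 1: a Jacobian identity.* By (7) and (14),
$$\begin{aligned}\{K,G\}+(1-\varepsilon)K\{K,\theta\}&=K_\nu\big(G_\tau+(1-\varepsilon)K\theta_\tau\big)-K_\tau\big(G_\nu+(1-\varepsilon)K\theta_\nu\big)\\&=K_\nu\big(K_\nu+2\kappa K^2+O(N^{3/2})\big)+\varepsilon K_\tau^2.\end{aligned}\tag{15}$$

Let $f$ be piecewise continuous, with $0\le f(s)\le C(1+s^2)^{-5/4}$. Put $F_i(s)=\int_0^st^if(t)\,dt$ for $i=0,1,2$. We evaluate $f$ and $F_i$ at $K$. Then
$$|F_0|+|F_1|\le C,\qquad |F_2|\le CN^{1/2}.$$
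Let $\phi=\zeta^m$, where $\zeta\in C_c^\infty(B_{3/4})$, $0\le\zeta\le1$, and $m\ge3$ is an integer.

We integrate the left side of (15) against $\phi f$. For its second term,
$$\Big|\int\phi fK\{K,\theta\}\Big|=\Big|\int F_1\{\theta,\phi\}\Big|\le C\int\zeta^{m-1}N.$$
For its first term,
$$\int\phi f\{K,G\}=\int G\{\phi,F_0\}=\int\phi_\nu G\,(F_0)_\tau-\int\phi_\tau GfK_\nu.$$
To remove the derivative in the direction $\tau$, note that
$$G\,(F_0)_\tau=KfK_\nu+\rho^2\sum_{i=1}^2\tau_i\{v_{x_i},F_0\}.$$
Put $\eta_i=\rho^2\tau_i\,\nu\cdot D\phi$. This is a function of $(x,Dv)$. Its derivative in the first variable is $O(|D^2\phi|)$, and in the second is $O(|D\phi|)$. Since $\{v_{x_1},v_{x_2}\}=-J$, (14) gives
$$\Big|\int\eta_i\{v_{x_i},F_0\}\Big|=\Big|\int F_0\{\eta_i,v_{x_i}\}\Big|\le C\int\big(|D^2\phi||D^2v|+|D\phi|J\big)\le C\int\zeta^{m-2}N.$$
Combining these estimates with (15), we obtain
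$$\int\phi f\big[K_\nu(K_\nu+2\kappa K^2)+\varepsilon K_\tau^2\big]\le C\int\zeta^{m-2}N+C\int\zeta^{m-1}N^{3/2}f|K_\nu|.\tag{16}$$

*Step 2: completing the square.* Let $w\simeq1$ be a Lipschitz function on $\mathcal R$, evaluated at $Dv$. Constants may now depend on its Lipschitz norm. We have $|w_\nu|\le C|D^2v\,\nu|\le CN^{1/2}$. Hence
$$\int\phi\, wfK^2K_\nu=-\int F_2\operatorname{div}(\phi w\nu)=-\int\phi\, w\kappa KF_2+O\Big(\int\zeta^{m-1}N\Big).\tag{17}$$

Put $S=K_\nu+(\kappa+w)K^2$. Then
$$S^2=K_\nu(K_\nu+2\kappa K^2)+2wK^2K_\nu+(\kappa+w)^2K^4.$$
We have $|K_\nu|\le|S|+CN^2$ and $N^{7/2}f\le CN$. So the last term of (16) is at most $\frac12\int\phi fS^2+C\int\zeta^{m-2}N$. Now (16) and (17) yield
$$\int\phi f\big(\tfrac12S^2+\varepsilon K_\tau^2\big)+\int\phi\big[2w\kappa KF_2-(\kappa+w)^2K^4f\big]\le C\int\zeta^{m-2}N.\tag{18}$$

*Step 3: the $L^p$ bound.* Let $1<p<3/2$ and $f=N^{p-4}$. Then
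$$KF_2=\frac{N^p}{p-1}+O(N),\qquad K^4f\le N^p.$$
Suppose that $\sigma^{-1}\le\kappa/w\le\sigma$, where
$$p<1+\frac{2\sigma}{(1+\sigma)^2}.$$
Then $\frac{2w\kappa}{p-1}-(\kappa+w)^2\ge c>0$. Take $m\ge2p/(p-1)$ and $\zeta=1$ on $B_{1/2}$. Young's inequality absorbs $\int\zeta^{m-2}N$ into $\int\zeta^mN^p$, so (18) gives
$$\int_{B_{1/2}}N^p+\int_{B_{1/2}\cap\{|K|\le1\}}\big(K_\nu^2+\varepsilon K_\tau^2\big)\le C.\tag{19}$$

Recall that $\kappa=\rho^{-3}D^2H(\tau,\tau)$. The choice $w=\sqrt{\lambda\Lambda}\,\rho^{-3}$ gives $\sigma=\sqrt{\Lambda/\lambda}$. This proves (19) for $p<p_*$, with $C=C(\lambda,\Lambda,p)$.

If $D^2H$ has a given modulus of continuity, take instead $w=\rho^{-3}\tilde A(\tau,\tau)$, where $\tilde A$ is a mollification of $D^2H$ at a small fixed scale. Then $\sigma$ is as close to $1$ as we wish, and every $p<3/2$ is allowed.

*Step 4: the endpoint.* If $D^2H$ is Lipschitz, take $w=\kappa$ and $f(s)=|s|^{-5/2}\mathbf 1_{\{1<|s|<L\}}$, with $L\ge4$. The square bracket in (18) equals
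$$\begin{cases}0,&|K|\le1,\\ -4\kappa^2|K|,&1<|K|<L,\\ 4\kappa^2|K|(\sqrt L-1),&|K|\ge L.\end{cases}$$
Choose $\zeta\in C_c^\infty(B_{1/2})$ equal to $1$ on $B_{1/4}$. By (18) and (19),
$$\int_{B_{1/4}\cap\{|K|\ge L\}}|K|\le CL^{-1/2}.$$
Together with (14), this proves the endpoint estimate for large $L$. For bounded $L$ it follows from (19).

*Step 5: the $L^q$ bound.* Introduce the complex function and vector field
$$Q=G+i\sqrt\varepsilon K,\qquad X=\nu-i\sqrt\varepsilon\,\tau.$$
By (4), $|Q|^2=\rho^4J$ and
$$\theta_\nu+i\sqrt\varepsilon\,\theta_\tau=\rho^{-2}(a_0+i\sqrt\varepsilon a_1)Q.$$
Since $\sqrt\varepsilon|K|\le|Q|$, (7) and (4) give
$$X\cdot DQ=-\kappa KQ+O(|Q|^2),\qquad \operatorname{div}X=\kappa K+O(|Q|).$$

Fix $0<s<1$ and a sign. On $\{\pm K\ge0\}$ put $P=1\mp iQ$. Then $\operatorname{Re}P\ge1$ and $|Q|\le|P|\le CN^{1/2}$. With principal powers,
$$\operatorname{div}(P^sX)=\kappa K\big[(1-s)P^s+sP^{s-1}\big]+O(N).$$
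The real part of the square bracket is at least $(1-s)\cos(\pi s/2)|P|^s$.

Multiply this identity by $\zeta\min\{(\pm K)_+,1\}$, with $\zeta$ as in Step 4. Integrate by parts and take real parts. Since $|P|\le C$ where $|K|\le1$, the two signs together give
$$\int_{B_{1/4}\cap\{|K|\ge1\}}|K|J^{s/2}\le C\int_{B_{1/2}}N+C\int_{B_{1/2}\cap\{|K|\le1\}}\big(|K_\nu|+\sqrt\varepsilon|K_\tau|\big).$$
By (19), the right side is at most $C(\lambda,\Lambda,s)$. Since $J\le CN$, we obtain $\int_{B_{1/4}}J^{1+s/2}\le C$. By (5), $Dh$ is bounded in $L^{2+s}(B_{1/4})$. ∎

## 6. The critical set

We first need a uniform decay estimate at critical points of ∞-harmonic functions. Its qualitative form follows from [X]. Lemma 6 gives a short independent proof.

**Lemma 10.** Let $u$ be ∞-harmonic in $B_1$, with $|Du|\le1/2$ and $Du(0)=0$. Then $|Du(x)|^3\le16|x|$ in $B_{1/2}$.

*Proof.* For $H=|\xi|^2/2$, use polar coordinates $(r,\theta)$ in $\xi$. Then $A_\varepsilon=a(r)\,\nu\otimes\nu+\varepsilon\,\tau\otimes\tau$, where $a\ge\varepsilon$, and $a=\varepsilon$ near $0$. The field
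$$\Psi_\beta=D\big[Y(r)(\beta_1\cos2\theta+\beta_2\sin2\theta)\big]$$
satisfies (12) provided that $y=rY'/Y$ solves
$$ry'=y-y^2+\frac a\varepsilon(4-y).$$
Take $y=2$ near $0$, so that $\Psi_\beta$ is smooth, and normalize $Y(1)=1$. Comparison with constants gives $2\le y\le4$. Thus $Y/r^2$ is nondecreasing, and $r^4\le Y\le r^2$ for $r\le1$.

The singular values of $\beta\mapsto\Psi_\beta(\xi)$ are $yY/r$ and $2Y/r$. Hence $|\Psi_\beta|\le4|\beta|$ on the unit disc, and
$$|\Psi_\beta(\xi_1)-\Psi_\beta(\xi_0)|\ge|\xi_1|^3|\beta|\qquad\text{if }4|\xi_0|\le|\xi_1|\le1.$$

Let $x\in B_{1/2}$ with $Du(x)\ne0$, and take $v_j$ from Lemma 5. For large $j$ we have $|Dv_j|\le1$ on $\overline B_{1/2}$, and the last inequality applies to $\xi_0=Dv_j(0)$ and $\xi_1=Dv_j(x)$. So there is $\beta$ with
$$\Psi_\beta(\xi_1)-\Psi_\beta(\xi_0)=x,\qquad |\beta|\le|x|/|\xi_1|^3.$$
Then $\Phi(x)=\Phi(0)$. Lemma 6 on $B_{1/2}$ forces $4|\beta|\ge1/4$. Thus $|Dv_j(x)|^3\le16|x|$, and we let $j\to\infty$. ∎

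By (2), it suffices to prove Theorem 1(b) and (c) when $R=1$ and $h\le1$ on $B_3$. For $x\in B_1$ with $h(x)>0$, let $r(x)$ be the largest $r\le1$ such that
$$|h-h(x)|\le\tfrac\delta2h(x)\quad\text{on }B_r(x).$$

**Lemma 11.** There is $\gamma=\gamma(\lambda,\Lambda)>0$ such that $\sqrt{h(x)}\le Cr(x)^\gamma$. If $H$ has a second-order Taylor expansion at $0$, this holds for every $\gamma\in(0,1/3)$, with $C=C(H,\gamma)$.

*Proof.* We use a compactness and stopping argument; compare [STU, §3]. By (F1), (F3) and Lemmas 4 and 5, the following holds.

(A) For each $\eta>0$ there is $\varrho(\eta)\in(0,1)$ such that $\operatorname{osc}_{B_{\varrho(\eta)}}\sqrt h\le\eta$, for all $H\in\mathcal H$ and all $u\in AM_H(B_1)$ with $h\le1$.

Next, there are $\varrho\in(0,1)$ and $\eta,s_0\in(0,1]$ with the following property.

(B) If $s\le s_0$, $\sqrt h\le s$ on $B_r(x)$, and $\sqrt{h(x)}\le\eta s$, then $\sqrt h\le\varrho^\gamma s$ on $B_{\varrho r}(x)$.

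For general $H$, this follows from (A) and (2). Take $s_0=1$, $\eta=1/4$ and $\varrho=\varrho(1/4)$, and define $\gamma$ by $\varrho^\gamma=1/2$.

Now suppose that $H$ has a second-order expansion at $0$, and let $\gamma<1/3$. Then $H^s$ converges to a quadratic form as $s\to0$. Consider an absolute minimizer for this form in $B_1$, with $h\le1$ and $h(0)=0$. By Lemma 10 and a linear change of variables, it satisfies $\sqrt{h(y)}\le C_1|y|^{1/3}$. Fix $\varrho<1/2$ with $C_1\varrho^{1/3}<\varrho^\gamma$. If (B) failed along a sequence $\eta,s_0\to0$, rescaling by (2) and applying Lemma 4 would contradict this bound. So (B) holds in this case too.

If $\sqrt{h(x)}\ge s_0/2$, then (A) gives $r(x)\ge c$, and we are done. Otherwise (A) gives $\sqrt h\le s_0$ on $B_{r_0}(x)$, where $r_0=\varrho(s_0/2)$. Put $r_n=\varrho^nr_0$ and $s_n=\varrho^{n\gamma}s_0$. Let $n$ be the first index with $\sqrt{h(x)}>\eta s_n$. Iterating (B) gives $\sqrt h\le s_n$ on $B_{r_n}(x)$. Applying (A) on this ball, with tolerance $\delta\eta/8$, gives $r(x)\ge cr_n$. Hence $\sqrt{h(x)}\le s_n\le Cr(x)^\gamma$. ∎

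**Proof of Theorem 1(b) and (c).** For $j\ge0$ let
$$E_j=\{x\in B_1:\ h(x)>0,\ 2^{-j-1}<r(x)\le2^{-j}\}.$$
Choose a maximal $2^{-j-3}$-separated set $\{x_{ji}\}_i\subset E_j$. Write $h_{ji}=h(x_{ji})$ and $r_{ji}=r(x_{ji})$. The discs $U_{ji}=B(x_{ji},r_{ji}/4)$ cover $E_j$. For each fixed $j$, the discs $\overline B(x_{ji},2r_{ji})$ have bounded overlap.

We claim that
$$\sum_ih_{ji}^\beta\le C_\beta\qquad\text{for all }\beta>0\text{ and }j\ge0.\tag{20}$$
For $j=0$ the number of terms is bounded. For $j\ge1$, maximality of $r_{ji}$ shows that $h$ takes one of the values $(1\pm\delta/2)h_{ji}$ on $\overline B(x_{ji},r_{ji})$. Property $(O_0)$ then gives
$$h_{ji}^\beta\le C_\beta\int_{\overline B(x_{ji},2r_{ji})\cap\{h>0\}}h^{\beta-1}\,d\mu_u.$$
These discs lie in $B_2$. Summing over $i$ and using (11) proves (20).

Apply Proposition 9 on $B(x_{ji},r_{ji})$, after the rescaling (2) with $s=\sqrt{h_{ji}}\le1$. This rescaling does not worsen the modulus of continuity of $D^2H$. For the respective ranges of exponents and classes of $H$, we get
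$$\begin{aligned}\int_{U_{ji}}|D^2u|^p&\le Ch_{ji}^{p/2}\,2^{-j(2-p)},\\ \int_{U_{ji}}(|D^2u|-L)_+&\le CL^{-1/2}h_{ji}^{3/4}\,2^{-j/2},\\ \int_{U_{ji}}|Dh^\alpha|^q&\le Ch_{ji}^{\alpha q}\,2^{j(q-2)}.\end{aligned}$$
By (20), the first two bounds are summable over $i$ and $j$.

For the third, use (1) to choose $\beta>0$ with
$$\omega:=2\gamma(\alpha q-\beta)-(q-2)>0.$$
In the case $\gamma=1/3$, first decrease $\gamma$ slightly, which preserves the strict inequality in (1). Lemma 11 gives
$$h_{ji}^{\alpha q}\,2^{j(q-2)}\le Ch_{ji}^\beta\,2^{-j\omega},$$
and this is summable by (20).

We have proved the required integral bounds on $B_1\cap\{h>0\}$. It remains to extend the weak derivatives across $\{h=0\}$. Let $\varphi$ be $u_{x_1}$, $u_{x_2}$ or $h^\alpha$. It is continuous and vanishes on $\{h=0\}$. For $\eta>0$, the function $\operatorname{sgn}(\varphi)(|\varphi|-\eta)_+$ vanishes near that set. It is therefore weakly differentiable in all of $B_1$, with the same integral bounds. Letting $\eta\to0$ shows that $\varphi$ is weakly differentiable in $B_1$, with derivative $\mathbf 1_{\{h>0\}}D\varphi$.

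Finally, the second bound gives $|\{x\in B_1:|D^2u|>2L\}|\le CL^{-3/2}$. This completes the proof of Theorem 1. ∎

Corollary 2 is the case $H=|\xi|^2/2$, with $\beta=2\alpha$.
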